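\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=420pt,marginratio=1:1]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\renewcommand\O{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\FF{\mathbb F}
\newcommand\LL{\mathbb L}
\newcommand\sK{\mathsf K}
\newcommand\sR{\mathsf R}
\newcommand\ft{\mathfrak t}
\newcommand\ba{\mathbf a}
\newcommand\bn{\mathbf n}
\newcommand\Mb{\overline M{}'}
\newcommand\vir{\mathrm{vir}}
\newcommand\CO{\mathsf{CO}}
\newcommand\Gr{\mathsf{Gr}}
\newcommand\dv{\operatorname{div}}
\newcommand\add{\operatorname{add}}
\newcommand\ex{\operatorname{ex}}
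\newcommand\rk{\operatorname{rk}}
\newcommand\RHom{R\mathcal Hom}
\newcommand\ext{\mathcal Ext}

\begin{document}
\title[Gromov-Witten and Seiberg-Witten cycles]{Gromov-Witten and Seiberg-Witten cycles of families of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth projective family of surfaces carries two kinds of virtual cycles of curves: one on the Hilbert scheme of divisors, which is the algebraic Seiberg-Witten cycle, and one on the space of stable maps of each genus. We prove a universal formula relating them in the homology of the Hilbert scheme. It holds for every family, curve class and genus, includes all multiple covers, and can be inverted. This extends Taubes' GW/SW correspondence to cycles and to arbitrary algebraic families.

The proof passes through stable pairs on the canonical bundle and uses Pardon's GW/PT correspondence. We show that the universal series attached to each type of $\C^*$-fixed component is separately rational and invariant under $q\leftrightarrow q^{-1}$. We give two applications. (1) If a curve class has degree at least $\max(1,4\dim B)$ on every curve, where $B$ is the base, then its Seiberg-Witten cycle equals its Gromov-Witten cycle in the arithmetic genus. (2) For a single surface, the GW/PT correspondence implies Taubes' formula whenever the curve class or the canonical class is nef.
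\end{abstract}
\maketitle

\section{Introduction}

In \cite{Tau}, C.~H.~Taubes identifies the Seiberg-Witten invariants of a symplectic 4-manifold with counts of pseudo-holomorphic curves. For a generic almost complex structure the only multiple covers in his counts are covers of tori, and he gives them special weights. Seiberg-Witten invariants also exist for families \cite{LL, BK, Cel}, and A.-K.~Liu introduced an algebraic version in order to count singular curves \cite{Liu1, Liu2}. In families, curves of negative index cannot be perturbed away, and covers of curves of every genus contribute (Example \ref{example}). The purpose of this paper is to find the GW/SW correspondence for all algebraic families.

Let $\pi:\cS\to B$ be a smooth projective family of surfaces over a smooth quasi-projective complex variety of dimension $b$, and let $K=\omega_{\cS/B}$. Denote by $H\to B$ the relative Hilbert scheme of effective divisors. For $C\in H$ put
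\[
v(C):=\tfrac12C(C-K),\qquad h(C):=1+\tfrac12C(C+K).
\]
The obstruction theory $R\pi_*\O_C(C)$ of M.~D\"urr, A.~Kabanov and Ch.~Okonek \cite{DKO} gives a cycle $[H]^\vir$ of dimension $b+v$, which we call the \emph{Seiberg-Witten cycle}. When $B$ is a point it defines the Poincar\'e invariants, and these are the gauge theoretic Seiberg-Witten invariants by \cite{DKO, CK}.

Let $\Mb_g(\cS/B)$ be the space of stable maps of genus $g\in\Z$ to the fibres, where the domain may be disconnected and the map is non-constant on each connected component. Its virtual dimension is $b+g-1-KC$. Sending a map to its image cycle $C$ gives a proper morphism \cite{FP}
\[
\dv:\Mb_g(\cS/B)\to H.
\]
Multiple covers will be recorded by the maps
\[
\add:H^{(r)}\to H,\qquad (C_1,\dots,C_r)\mapsto C=C_1+2C_2+\dots+rC_r.
\]
Here $H^{(r)}\subset H\times_B\dots\times_BH$ is the union of the components on which $C_r\ne0$. The other $C_k$ may be zero. For classes $x,y$ on spaces over $B$ write $x\cdot y=\Delta_B^!(x\times y)$. Then $[H^{(r)}]^\vir$ is the restriction of the $r$-fold product of $[H]^\vir$.

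Let $c_1,c_2$ be the Chern classes of $T_{\cS/B}$, and let $x_k=c_1(\O(C_k))$ on $\cS\times_BH^{(r)}$. A monomial $\mu$ in these classes gives a class $\kappa_\mu:=\pi_*\mu$ of (complex) degree $\deg\mu-2$ on $H^{(r)}$. We call $\mu$ and $\kappa_\mu$ \emph{mixed} if some $x_k$ occurs in $\mu$, and \emph{pure} otherwise. The mixed classes of degree $0$ are the intersection numbers $C_kC_l$ and $-KC_k$.

We write $H_*$ for Borel-Moore homology with rational coefficients. Identities on $H$ are to be read on the divisors of any fixed positive degree with respect to a relative polarization, so sums over $r$ are finite. Our main result is the following.

\begin{theorem}\label{main}
For each $r\ge1$, each $g\in\Z$, and each value of the numbers $C_kC_l$ and $KC_k$, there is a polynomial $W_{r,g}$ over $\Q$ in the mixed $\kappa$-classes of positive degree such that, for every family $\cS\to B$,
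\[
\dv_*[\Mb_g(\cS/B)]^\vir=\sum_{r\ge1}\add_*\big(W_{r,g}\cap[H^{(r)}]^\vir\big)\quad\text{in }H_*(H).
\]
The polynomial $W_{r,g}$ is homogeneous of degree $\sum_kv(C_k)-(g-1-KC)$, and $W_{1,h}=1$.
\end{theorem}

The weights are canonical. In \eqref{Phi} we define a series $\Phi_r(q)$ of tautological integrals over products of Hilbert schemes of points. Then $W_{r,g}$ is the part of the stated degree of the coefficient of $u^{2g-2}$ in $\Phi_r(-e^{iu})$. This substitution is meaningful because of our second result.

\begin{theorem}\label{rational}
For each $r$ there are rational functions $A_{kl},A_k,f_\mu\in\Q(q+q^{-1})$ such that, for every family,
\begin{equation}\label{product}
\Phi_r=\prod_{k\le l}A_{kl}^{C_kC_l}\,\prod_kA_k^{v(C_k)}\,\exp\Big(\sum_{\mu\ \mathrm{mixed},\ \deg\mu\ge3}f_\mu\kappa_\mu\Big).
\end{equation}
\end{theorem}

The formula of Theorem \ref{main} is triangular. Define the \emph{Gromov-Taubes cycle} $\Gr$ to be $[B]$ on the component of the zero divisor, and elsewhere by
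\[
\Gr:=\dv_*[\Mb_h(\cS/B)]^\vir-\sum_{r\ge2}\add_*\big(W_{r,h}\cap(\Gr\cdot\ldots\cdot\Gr)|_{H^{(r)}}\big).
\]
For $r\ge2$ every $C_k$ has smaller degree than $C$, so this recursion terminates. It uses only stable maps and the universal weights. Induction on the degree gives:

\begin{corollary}
For every family $\cS\to B$ we have $[H]^\vir=\Gr$. In particular, the cycles $\dv_*[\Mb_g]^\vir$ of all genera are universally determined by those with $g=h$.
\end{corollary}

We give two applications, in which the terms with $r\ge2$ can be controlled. The first is an effective range in which they vanish. It imposes no condition on the actual dimension of the locus of non-reduced curves.

\begin{theorem}\label{positive}
Let $m\ge\max(1,4b)$. Consider a connected component of $H$ such that each of its divisors $C$ satisfies $C\Gamma\ge m$ for all irreducible curves $\Gamma$ in the same fibre. On this component
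\[
\dv_*[\Mb_{h-\delta}(\cS/B)]^\vir=W_{1,h-\delta}\cap[H]^\vir\qquad\text{for all }\delta<\tfrac m2-b.
\]
In particular $\dv_*[\Mb_h]^\vir=[H]^\vir$, and $\dv_*[\Mb_g]^\vir=0$ for $g>h$.
\end{theorem}

The second concerns a single surface $S$. In \cite{Koo}, M.~Kool relates stable pairs on the zero section of $K_S$ to Poincar\'e invariants. He deduces that the GW/PT correspondence implies Taubes' formula for irreducible classes and, under further hypotheses, for sufficiently ample classes. He asks whether the other fixed components can be handled so as to remove these restrictions.

\begin{theorem}\label{taubes}
Let $S$ be a smooth connected projective surface and $\beta\ne0$ an effective class. Assume that $\beta$ or $K_S$ is nef. Unless $\beta^2=K_S\beta=0$, we have
\[
\dv_*[\Mb_h(S,\beta)]^\vir=[H_\beta]^\vir.
\]
If $\beta^2=K_S\beta=0$, then $h=1$ and
\[
\dv_*[\Mb_1(S,\beta)]^\vir=\sum_{\beta_1+2\beta_2+\dots=\beta}\add_*\big([H_{\beta_1}]^\vir\times[H_{\beta_2}]^\vir\times\cdots\big).
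\]
\end{theorem}

On taking degrees, the second formula says that the Gromov-Witten series along the ray of $\beta$ is $\prod_{k\ge1}SW(x^k)$, where $SW(x)=\sum_\alpha SW(\alpha)x^\alpha$. This is the form which Taubes' weights for tori take in the work of E.~Ionel and T.~Parker \cite{IP}.

We build on two main sources. One is J.~Pardon's proof of the GW/PT correspondence for families \cite{Par}. The other is the description by A.~Gholampour and R.~P.~Thomas \cite{GT} of fixed stable pairs on one local surface through nested Hilbert schemes. Proposition \ref{cycle} is the family version of their comparison theorem, which in turn extends a formula of \cite{Koo}. Together these show that a \emph{sum} over all fixed components is rational. Section \ref{separate} separates its terms, and this is what produces the weights.

Thickened components are also studied in \cite{KT}. The use of families and stable pairs to compute Gromov-Witten invariants of K3 and abelian surfaces is due to \cite{PT2, OP}. The terms with $r=1$ are the integrals behind the node polynomials of \cite{KST, Laa}.

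Our identities are in homology, and we make no claim in Chow groups. For $b>0$ we work only with the algebraic cycle $[H]^\vir$ and do not compare it with gauge theory. For the classes excluded from Theorem \ref{taubes}, Theorem \ref{main} still holds, but we do not reduce its weights to those of Taubes.

\section{GW/Poincar\'e correspondence}\label{correspondence}

In this section we compute the virtual cycles of all fixed components (Proposition \ref{cycle}) and compare their sum with stable maps (Proposition \ref{total}). We then deduce Theorem \ref{main} from Theorem \ref{rational}.

\subsection{The series $\Phi_r$}

Let $\pi:\cS\to T$ be a smooth projective family of possibly disconnected surfaces over a quasi-projective scheme, with line bundles $L_1,\dots,L_r$. For $\bn=(n_0,\dots,n_{r-1})$ let
\[
p:\cS^{[\bn]}=\cS^{[n_0]}\times_T\dots\times_T\cS^{[n_{r-1}]}\to T
\]
be the product of the relative Hilbert schemes of points, with universal subschemes $Z_i$ and ideal sheaves $I_i$. Put $n_r=0$ and $I_r=\O$. Let $\ft$ be the standard character of $\C^*$, and set
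\[
D_i=L_{i+1}\otimes\dots\otimes L_r,\qquad J_i=I_i\otimes D_i,\qquad y=K\otimes\ft.
\]
In equivariant $K$-theory define
\begin{equation}\label{tangent}
F=\sum_{i=0}^{r-1}(1-J_i^\vee)y^{-i},\qquad \mathbb T=R\pi_*\big(F-F^\vee y-(1-y)F^\vee F\big).
\end{equation}
Let $\mathbb T^f$ and $N$ be the fixed and moving parts of $\mathbb T$. We also need the Carlsson-Okounkov classes \cite{CO}
\[
\CO_k=R\pi_*L_k-\RHom_\pi(I_k,I_{k-1}\otimes L_k),\qquad 1\le k\le r.
\]
Equivariant Euler classes for $\C^*$ will be evaluated at $t=c_1(\ft)=1$. Define
\begin{equation}\label{Phi}
\Phi_r:=\sum_\bn q^{\chi_0+|\bn|}\,p_*\frac{\prod_{k}c_{n_{k-1}+n_k}(\CO_k)}{e(N)}\ \in H^*(T,\Q)(\!(q)\!),
\end{equation}
where $|\bn|=\sum n_i$ and $\chi_0=-\sum_i\big(\tfrac12D_i(D_i+K)+iKD_i\big)$. The series of the introduction is the case $T=H^{(r)}$, $L_k=\O(C_k)$.

By Jouanolou's trick, a quasi-projective scheme has an affine bundle with affine total space. Pull-back to it is an isomorphism on Chow groups and on cohomology. Its use in the next two lemmas follows \cite{GT}.

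\begin{lemma}\label{bundle}
After pull-back to such an affine bundle over $\cS^{[\bn]}$, the class $\CO_k$ is represented by a vector bundle of rank $n_{k-1}+n_k$. A section $s$ of $L_k$ induces a section of this bundle whose zero scheme is the locus where $s\cdot I_k\subset I_{k-1}\otimes L_k$.
\end{lemma}
\begin{proof}
Choose a locally free resolution $0\to E_1\to E_0\to I_k\to0$, and put $Q^j=\pi_*(E_j^\vee\otimes L_k|_{Z_{k-1}})$. The complex of vector bundles $Q^0\to Q^1$ has rank $n_{k-1}$ and represents $\RHom_\pi(I_k,L_k|_{Z_{k-1}})$. The sheaf
\[
V=\pi_*\ext^1(I_k,L_k)=\pi_*\ext^2(\O_{Z_k},L_k)
\]
is locally free of rank $n_k$, and $\CO_k=V+Q^0-Q^1$. Since $\ext^2(I_k,-)=0$, the bundle $V$ surjects onto
\[
\pi_*\ext^1(I_k,L_k|_{Z_{k-1}})=\operatorname{coker}(Q^0\to Q^1).
\]
On an affine scheme this map lifts to $Q^1$. The kernel of the resulting surjection $Q^0\oplus V\to Q^1$ is the required bundle. The composition $E_0\to I_k\xrightarrow{s}L_k\to L_k|_{Z_{k-1}}$ is a section $\tau$ of $Q^0$ mapping to zero in $Q^1$, and $(\tau,0)$ is the required section.
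\end{proof}

Thus the Chern classes of $\CO_k$ vanish above its rank, so $\Phi_r$ is multiplicative under disjoint unions of families over $T$. If $L_r=\O$, then $\CO_r=\pi_*\O_{Z_{r-1}}$ has a nowhere vanishing section unless $n_{r-1}=0$. Hence
\begin{equation}\label{stable}
\Phi_r(L_1,\dots,L_{r-1},\O)=\Phi_{r-1}(L_1,\dots,L_{r-1}),\qquad\Phi_r(\O,\dots,\O)=1.
\end{equation}

\subsection{Virtual cycle}

Return to $\cS\to B$. Let $X\to B$ be the total space of $K$, with $\C^*$ scaling its fibres, and let $P(X/B)$ be the space of stable pairs with compact support. Since $B$ is smooth, relative obstruction theories over $B$ give absolute ones with the same virtual cycles. Let $Y_\bn$ be the scheme $\cS^{[\bn]}$ formed over $T=H^{(r)}$, with the virtual cycle pulled back from $H^{(r)}$. Let
\[
\iota:M_\bn\hookrightarrow Y_\bn
\]
be the closed subscheme where $I_k(-C_k)\subset I_{k-1}$ for all $k$.

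\begin{proposition}\label{cycle}
The non-zero pairs in $P(X/B)^{\C^*}$ form the disjoint union of the $M_\bn$ over all $r\geq1$ and all $\bn$. On $M_\bn$ the underlying cycle is $\sum kC_k$, the holomorphic Euler characteristic is $\chi_0+|\bn|$, and the virtual normal bundle is $N$. The induced virtual cycle satisfies
\[
\iota_*[M_\bn]^\vir=\prod_kc_{n_{k-1}+n_k}(\CO_k)\cap[Y_\bn]^\vir.
\]
\end{proposition}

We first show that it suffices to compare obstruction theories in $K$-theory.

\begin{lemma}\label{siebert}
Let $\iota:M\hookrightarrow Y$ be a closed embedding of quasi-projective schemes with perfect obstruction theories. Suppose that $T_M^\vir=\iota^*(T_Y^\vir-\gamma)$ for some $\gamma\in K^0(Y)$. Suppose also that, on an affine bundle over $Y$ with affine total space, the preimage of $M$ is the zero scheme of a section of a vector bundle $G$ of class $\gamma$. Then $\iota_*[M]^\vir=c_{\rk\gamma}(\gamma)\cap[Y]^\vir$.
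\end{lemma}
\begin{proof}
By Siebert's formula \cite[Thm.~4.6]{Sie}, a virtual cycle on a quasi-projective scheme depends only on the scheme and the $K$-theory class of $T^\vir$. On the affine bundle the cotangent complex splits as the sum of the pulled-back one and the relative cotangent bundle. So both obstruction theories lift, with virtual cycles the flat pull-backs, and we may assume that $Y$ is affine.

Let $E\to\LL_Y$ be its obstruction theory. The section gives maps
\[
G^\vee|_M\to\LL_{M/Y}[-1]\to\LL_Y|_M.
\]
The cone of $E|_M\to\LL_Y|_M$ has cohomology only in degrees $\le-2$, and $M$ is affine, so the composition lifts to $E|_M$. The cone of the lift is a perfect obstruction theory on $M$, compatible with $E$ and with the relative theory $G^\vee[1]$. By functoriality of virtual pull-backs \cite{Man}, its virtual cycle is the localized top Chern class of $G$ applied to $[Y]^\vir$. By Siebert's formula this cycle is $[M]^\vir$.
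\end{proof}

\begin{proof}[Proof of Proposition \ref{cycle}]
Consider a family of fixed pairs over a $B$-scheme $T$. The push-forward of its sheaf to $\cS_T$ has a weight decomposition $\bigoplus_{i=0}^{r-1}G_i\otimes y^{-i}$ with $G_{r-1}\ne0$. The section makes each $G_i$ a family of stable pairs on $\cS_T$. The $\O_X$-module structure amounts to morphisms of pairs $G_i\to G_{i+1}$.

We use the duality between pairs on surfaces and Hilbert schemes \cite[App.~B]{PT1}. The functor $\ext^1(-,\O)$ is an anti-equivalence on $T$-flat families of pure $1$-dimensional sheaves. The derived dual of $\{\O\to G_i\}$ is a flat family $J_i$ of rank one torsion free sheaves, fitting into
\[
0\to\O\to J_i\to\ext^1(G_i,\O)\to0.
\]
Conversely, such a family $J_i$ with a fibrewise non-zero section gives back the pair $G_i=\ext^1(J_i/\O,\O)$. We can write $J_i=I_{Z_i}(D_i)$, where $D_i$ is the divisor of the section and $Z_i\subset D_i$ is finite and flat over $T$.

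Under this duality, morphisms of pairs $G_{k-1}\to G_k$ correspond to maps $J_k\to J_{k-1}$ preserving the sections. Such a map extends over the relative codimension two subscheme $Z_k$ to a map $\O(D_k)\to\O(D_{k-1})$. It therefore exists, and is then unique, exactly when $C_k=D_{k-1}-D_k$ is a relative effective divisor and $I_k(-C_k)\subset I_{k-1}$. Here $D_r=0$. This identifies the fixed scheme. The cycle is $\sum D_i=\sum kC_k$, and Riemann-Roch gives $\sum_i\chi(G_i\otimes K^{-i})=\chi_0+|\bn|$.

The class of $G_i$ is $1-J_i^\vee$. The relative virtual tangent bundle of $P(X/B)$ is $\chi_X(\O,F)+\chi_X(F,\O)-\chi_X(F,F)$, where $\chi_X$ denotes relative $R\mathrm{Hom}$. The zero section has normal bundle $y$, so this class is $\mathbb T$. Its weight zero part is
\begin{align*}
\mathbb T^f&=R\pi_*\Big(G_0-\sum_{i=0}^{r-1}G_i^\vee(G_i-G_{i+1})\Big)\\
&=\sum_{k=1}^r\big(\RHom_\pi(J_k,J_{k-1})-\RHom_\pi(J_{k-1},J_{k-1})\big)\\
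&=\sum_{k=1}^r\big(R\pi_*\O_{C_k}(C_k)+T_{\cS^{[n_{k-1}]}/B}-\CO_k\big),
\end{align*}
where $G_r=0$. This is $T^\vir_{Y_\bn/B}-\sum_k\CO_k$. Now apply Lemmas \ref{bundle} and \ref{siebert}.
\end{proof}

\subsection{Relation to Gromov-Witten cycles}

We use the following case of \cite[Thm.~1.7]{Par}.

\begin{theorem}[Pardon]\label{pardon}
Let $X\to B$ be a smooth, not necessarily proper, family of 3-folds with fibrewise trivial canonical bundle over a smooth variety. Let $\gamma$ be a compactly supported cohomology class on the space of compact 1-cycles in the fibres. Then $\sum_\chi q^\chi\int_{[P_\chi(X/B)]^\vir}\gamma$ is a rational function of $q$, and its expansion at $q=-e^{iu}$ is $\sum_gu^{2g-2}\int_{[\Mb_g(X/B)]^\vir}\gamma$.
\end{theorem}

Write $\sR=\Q(q+q^{-1})$, a subfield of $\sK=\Q(\!(q)\!)$. Let $\mathbb V$ be the complex on $\Mb_g(\cS/B)$ whose fibre at a map $f$ is $R\Gamma(f^*K)$.

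\begin{proposition}\label{total}
The series $\sum_r\add_*(\Phi_r\cap[H^{(r)}]^\vir)$ lies in $H_*(H)\otimes\sR$. Its expansion at $q=-e^{iu}$ is
\[
\sum_gu^{2g-2}\dv_*\big(c(-\mathbb V)\cap[\Mb_g(\cS/B)]^\vir\big).
\]
\end{proposition}
\begin{proof}
Let $Z$ be the space of compact 1-cycles of the given degree in the fibres of $X\to B$. It is open in a relative Chow variety of the projective completion of $K$. An invariant compact curve lies in the zero section, so as a topological space $Z^{\C^*}$ is the corresponding part of $H$.

Stable pairs and stable maps map properly to $Z$. Their equivariant virtual cycles all have dimension $b$, so they define two series with coefficients in the single finite-dimensional space $H_{2b}^{\C^*}(Z)$. For $n\gg0$ this space is
\[
H_{2b+2n}(Z_n),\qquad Z_n=Z\times_{\C^*}(\C^{n+1}\setminus0).
\]
Here $Z_n$ is the cycle space of the family $X\times_{\C^*}(\C^{n+1}\setminus0)\to B\times\PP^n$, and the equivariant cycles are the virtual cycles of this family. Compactly supported cohomology is dual to Borel-Moore homology. So by Theorem \ref{pardon} the stable pair series in $H_{2b}^{\C^*}(Z)$ is rational, and it expands to the stable map series. The latter is even in $u$, so the former has coefficients in $\sR$.

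By the localization theorem, push-forward is an isomorphism
\[
H_*(H)[t,t^{-1}]\to H_*^{\C^*}(Z)[t^{-1}].
\]
Apply its inverse to both series and put $t=1$. Virtual localization \cite{GP} computes the results. For stable pairs we obtain the first series, by Proposition \ref{cycle}. For stable maps the fixed locus is $\Mb_g(\cS/B)$, with its usual virtual cycle and with virtual normal bundle $\mathbb V\otimes\ft$. This gives the second series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{rational}, proved in the next section, we may put $q+q^{-1}=-2\cos u$ in each graded piece of each $\Phi_r$. Define $W_{r,g}$ as in the introduction. In Proposition \ref{total} take the coefficient of $u^{2g-2}$, and then its part of dimension $b+g-1-KC$. On the stable map side only $c_0(-\mathbb V)=1$ survives, which gives the formula.

For $r=1$, Serre duality gives $N=-(\mathbb T^f)^\vee\otimes\ft$. The degree zero part of $\Phi_1$ is therefore
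\[
q^{1-h}\sum_n(-q)^n\int_{S^{[n]}}c_n(L^{[n]})\frac{c(T_{S^{[n]}})}{c(L^{[n]})}=q^{1-h}(1+q)^{2h-2},
\]
where $S$ is a fibre and $L^{[n]}$ is the tautological bundle of $L=\O(C)$. The integrals are evaluated in the proof of \cite[Thm.~1.1]{Koo}. The result equals $(2\sin(u/2))^{2h-2}$, so $W_{1,h}=1$.
\end{proof}

\section{Separating the fixed components}\label{separate}

Proposition \ref{universal} of Appendix \ref{AppA} shows that \eqref{product} holds with some $A_{kl},A_k\in\sK^*$ and $f_\mu\in\sK$. We must show that these series lie in $\sR$. We test them on the multiples of one curve. The idea is to make one of the divisors $C_j$ so large that the different decompositions have widely different virtual dimensions, and then to extrapolate back to small $C_j$.

\begin{lemma}\label{recurrence}
Let $k\subset k'$ be fields of characteristic zero. Let $z(m)=\sum_\Lambda p_\Lambda(m)\Lambda^m$ be a finite sum, with $\Lambda\in k'^*$ and $p_\Lambda\in k'[m]$. If $z(m)\in k$ for all $m\gg0$, then $z(m)\in k$ for all $m$.
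\end{lemma}
\begin{proof}
The sequence $z$ and each of its tails have the same monic minimal linear recurrence, with characteristic polynomial $\prod(x-\Lambda)^{1+\deg p_\Lambda}$. Its coefficients are the unique solution of a linear system whose entries come from a tail, so they lie in $k$. Its constant term is non-zero, so it can be run backwards.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
Fix $\ell\ge1$. Let $\Gamma$ be a torus invariant section of the Hirzebruch surface $\FF_\ell$ with $\Gamma^2=\ell$. At its two fixed points the normal and tangent weights are
\begin{equation}\label{weights}
(s_1,s_2),\qquad(s_1-\ell s_2,-s_2).
\end{equation}
Linearize $\O(\Gamma)$ so that its canonical section is invariant. Our results apply equivariantly, by using the associated families over $(\PP^n)^2$ for all $n$. Put $s_1=\epsilon$ and $s_2=\sigma\epsilon$, and work in $\sK(\sigma)(\!(\epsilon)\!)$. Call an element \emph{rational} if it lies in $\sR(\sigma)(\!(\epsilon)\!)$.

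For a finitely supported sequence $\ba=(a_1,a_2,\dots)$ of non-negative integers, let $\Phi(\ba)$ be the equivariant series $\Phi_r$ for $L_k=\O(a_k\Gamma)$. By \eqref{stable} it is independent of $r\gg0$. The linear system $|m\Gamma|$ is unobstructed, has isolated fixed points, and has dimension
\[
v(m)=\tfrac\ell2m(m+1)+m.
\]
Let $\omega(m)\in\Q(\sigma)^*\epsilon^{-v(m)}$ be the inverse Euler class of its tangent space at $m\Gamma$. For $j\ge1$, $d\ge0$ and $\ba'=(a_1,\dots,a_{j-1})$, define
\[
Z_j(\ba',d)=\sum_{ja_j+(j+1)a_{j+1}+\dots=d}\Phi(\ba',a_j,a_{j+1},\dots)\prod_{k\ge j}\omega(a_k).
\]
We claim that all $Z_j(\ba',d)$ are rational, and we argue by induction on $j$.

\smallskip
\emph{Step 1: the case $j=1$.} The points of the spaces $H^{(r)}$ lying over $d\Gamma$ are the tuples $(a_k\Gamma)_k$ with $\sum ka_k=d$. Hence $Z_1(d)$ is the coefficient of the fixed point $d\Gamma$ in the localization of the series of Proposition \ref{total}. So it is rational.

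\smallskip
\emph{Step 2: large $a_j$.} Assume the claim for $j$ and fix $\ba'$. We prove by induction on $d$ that $Z_{j+1}((\ba',m),d)$ is rational for all $m\ge0$. By definition
\[
\frac{Z_j(\ba',jm+d)}{\omega(m)}=\sum_{-d/j\le i\le m}\frac{\omega(m-i)}{\omega(m)}\,Z_{j+1}\big((\ba',m-i),d+ji\big).
\]
The left side is rational, and so are the terms with $i<0$ by the induction on $d$.

The function $v$ is increasing and superadditive on the non-negative reals, and each $\Phi(\ba)$ is a power series in $\epsilon$. So the term with index $i\ge1$ has $\epsilon$-adic order at least
\[
v(m)-v(m-i)-v\Big(\frac{d+ji}{j+1}\Big).
\]
This expression is concave in $i$. At $i=1$ it grows linearly with $m$, and at $i=m$ it grows quadratically. It therefore tends to infinity with $m$, uniformly for $1\le i\le m$. We conclude:
\begin{equation}\label{eventually}
\text{for each }\nu,\quad[\epsilon^\nu]\,Z_{j+1}((\ba',m),d)\in\sR(\sigma)\quad\text{for all }m\gg0.
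\end{equation}

\smallskip
\emph{Step 3: extrapolation.} Let $\varphi(m)\in\sK^*$ be the constant term in $\epsilon$ of $\Phi$ at the sequence with $a_j=m$ and all other entries zero. By Proposition \ref{universal},
\[
\varphi(m)=A_{jj}^{\ell m^2}A_j^{v(m)}=\alpha^{m(m+1)/2}\alpha'^{\,m}
\]
for some $\alpha,\alpha'\in\sK^*$. The case $\ba'=0$, $d=\nu=0$ of \eqref{eventually} uses only the claim for $j$. It gives $\varphi(m)\in\sK\cap\sR(\sigma)=\sR$ for $m\gg0$. Taking successive ratios gives $\alpha,\alpha'\in\sR$. Hence $\varphi(m)\in\sR$ for all $m$.

Now let $a_j=m$ vary while all other entries of $\ba$ stay fixed. Each $\kappa_\mu$ is polynomial in $m$, so Proposition \ref{universal} gives
\[
\Phi(\ba)=\varphi(m)\,\Lambda^m\sum_{\nu\ge0}p_\nu(m)\epsilon^\nu,
\]
with $\Lambda\in\sK^*$ and $p_\nu\in\sK(\sigma)[m]$ depending on the other entries. The sum defining $Z_{j+1}((\ba',m),d)$ is finite, and neither its index set nor its factors $\omega(a_k)$ depend on $m$. So Lemma \ref{recurrence} applies to the coefficient in \eqref{eventually} divided by $\varphi(m)$. This coefficient therefore lies in $\sR(\sigma)$ for all $m\ge0$, which completes both inductions.

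\smallskip
\emph{Step 4: conclusion.} In particular $\Phi(a_1,\dots,a_r)=Z_{r+1}((a_1,\dots,a_r),0)$ is rational for every $\ell$. The constant terms show that $A_{kk}^\ell A_k^{\ell+1}\in\sR$ for $\ell=1,2$, so $A_{kk},A_k\in\sR$. Taking $\ell=1$ and $a_k=a_l=1$, with all other entries zero, gives $A_{kl}\in\sR$. Finally, dividing by the constant term and taking logarithms shows that $\sum f_\mu\kappa_\mu$ is rational on all these geometries. Lemma \ref{test}, applied in each degree with coefficients in the vector space $\sK/\sR$, gives $f_\mu\in\sR$.
\end{proof}

\section{Multiple covers and positivity}

Write $v_k=v(C_k)$, and define the \emph{excess} of $(C_1,\dots,C_r)$ by $\ex=v(C)-\sum v_k$. Substituting $-KC_k=2v_k-C_k^2$ gives
\begin{equation}\label{excess}
\ex=\tfrac12\Big(C^2-\sum_kkC_k^2\Big)+\sum_k(k-1)v_k.
\end{equation}
The weight $W_{r,h-\delta}$ has degree $\delta-\ex$. Moreover $[H^{(r)}]^\vir$ vanishes if one of its factors has negative dimension. So a component contributes to Theorem \ref{main} in genus $h-\delta$ only if
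\begin{equation}\label{necessary}
\ex\le\delta\qquad\text{and}\qquad v_k\ge-b\ \text{ for all }k.
\end{equation}

\begin{lemma}\label{hodge}
Suppose that $C^2>0$ and $CC_k\ge0$ for all $k$. Then
\[
\ex\ge\sum_{k\ge2}\Big(\frac k4\,CC_k+(k-1)v_k\Big).
\]
\end{lemma}
\begin{proof}
Put $z=\sum_{k\ge2}k\,CC_k$. Then $CC_1=C^2-z$ and $0\le z\le C^2$. For $k\ge2$ we have $CC_k\le z/2$, so $\sum_{k\ge2}k(CC_k)^2\le z^2/2$. The Hodge index theorem gives $C_k^2\le(CC_k)^2/C^2$. Therefore
\[
\sum_kkC_k^2\le\frac{(C^2-z)^2+z^2/2}{C^2}=C^2-2z+\frac{3z^2}{2C^2}\le C^2-\frac z2.
\]
Insert this in \eqref{excess}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
Consider a contributing component with $r\ge2$. By \eqref{necessary}, each non-zero $C_k$ with $k\ge2$ adds at least
\[
\frac{km}4-(k-1)b=b+k\Big(\frac m4-b\Big)\ge\frac m2-b>0
\]
to the bound of Lemma \ref{hodge}. Since $C_r\ne0$, we get $\ex\ge m/2-b>\delta$, contradicting \eqref{necessary}. So only $r=1$ contributes. The last assertions hold because $W_{1,h}=1$ and $W_{1,g}$ has degree $h-g$.
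\end{proof}

\begin{proof}[Proof of Theorem \ref{taubes}]
If $v(\beta)<0$, both sides have negative dimension, so assume $v(\beta)\ge0$. Consider a contributing tuple with $r\ge2$. By \eqref{necessary} it has $\ex\le0$ and all $v_k\ge0$.

We claim that $CC_k\ge0$ for all $k$. This is clear if $\beta$ is nef. If $K_S$ is nef, then $C^2\ge KC\ge0$ and $C_k^2\ge KC_k\ge0$. These effective classes lie in the closed positive cone, and the claim follows.

Suppose $C^2>0$. Lemma \ref{hodge} forces $CC_k=0$ for $k\ge2$. The Hodge index theorem then gives $C_1^2\le C^2$, $C_k^2\le0$ for $k\ge2$, and $C_r^2<0$. So $\ex>0$ by \eqref{excess}, a contradiction.

Hence $C^2=0$. Then $CC_k=0$ for all $k$, so $C_k^2\le0$, with equality only if $C_k$ is numerically proportional to $C$. Now \eqref{excess} forces $C_k^2=0$ for all $k$, and $v_r=0$. Thus $KC_r=0$, so $KC=0$, and all the numbers $C_kC_l$ and $KC_k$ vanish.

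So terms with $r\ge2$ occur only if $\beta^2=K_S\beta=0$. In that case $v(\beta)=0$, so every tuple with non-zero virtual cycle has $\ex\le0$ and is of the type just found. By \eqref{product} the degree zero part of $\Phi_r$ equals $1$ on such a tuple, so $W_{r,1}=1$.
\end{proof}

\appendix

\section{Universality}\label{AppA}

We work with arbitrary line bundles $L_k$ as in \eqref{Phi}, and put $x_k=c_1(L_k)$. The test geometries $(\FF_\ell,\O(a_k\Gamma))$ are those of Section \ref{separate}.

\begin{lemma}\label{test}
Let $f$ be a finite linear combination of mixed monomials of degree at least $2$, with coefficients in a $\Q$-vector space. If its equivariant integral vanishes on every test geometry, then $f=0$.
\end{lemma}
\begin{proof}
Write $f=\sum_{\mathbf m\ne0}f_{\mathbf m}x^{\mathbf m}$, where $f_{\mathbf m}$ is a symmetric polynomial in the two Chern roots. Varying the $a_k$ separates the multi-indices $\mathbf m$. Put $i=|\mathbf m|$. Only the two fixed points on $\Gamma$ contribute, so \eqref{weights} gives
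\[
f_{\mathbf m}(s_1,s_2)\,s_1^{i-1}=f_{\mathbf m}(s_1-\ell s_2,-s_2)\,(s_1-\ell s_2)^{i-1}\qquad\text{for all }\ell\ge1.
\]
Hence $f_{\mathbf m}(z,-s_2)z^{i-1}$ is independent of $z$. If $f_{\mathbf m}\ne0$, this forces $i=1$ and, by symmetry, $f_{\mathbf m}$ constant. That is excluded by the degree assumption.
\end{proof}

\begin{proposition}\label{universal}
For each $r$ there are $A_{kl},A_k\in\sK^*$ and $f_\mu\in\Q[[q]]$ such that \eqref{product} holds for all $(\cS\to T,L_1,\dots,L_r)$, with $L_k$ in place of $C_k$.
\end{proposition}
\begin{proof}
Let $N_0$ be the class $N$ for $\bn=0$. Each of its weight spaces is $R\pi_*$ of a Laurent polynomial in $K,L_1,\dots,L_r$ which vanishes when all $L_k=1$. The ranks of these weight spaces, and also $\chi_0$, are integral linear combinations of the $L_kL_l$ and $v(L_k)$. By Grothendieck-Riemann-Roch, the first term $q^{\chi_0}/e(N_0)$ of $\Phi_r$ thus has the required form. Let $P$ be $\Phi_r$ divided by this term.

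We first show that each graded piece of each $q$-coefficient of $P$ is a universal polynomial in the pure and mixed $\kappa_\mu$. This is the recursion of \cite[Sect.~3]{EGL}, used for families in \cite{Laa}. Consider polynomials on $\cS^{[\bn]}\times_T\cS^m$ in the Chern characters of the universal ideals and of the diagonals, and in the classes $c_1,c_2,x_k$ from the $m$ factors. The ranks of the weight spaces of $N-N_0$ depend only on $\bn$. So Grothendieck-Riemann-Roch writes our integrals universally as push-forwards of such polynomials.

If $n=n_i>0$, pull back along the degree $n$ map $\cS^{[n-1,n]}\to\cS^{[n]}$ and push forward along
\[
\cS^{[n-1,n]}=\PP(I)\to\cS^{[n-1]}\times_T\cS.
\]
The two universal ideals differ by $\O(1)\otimes\O_\Delta$, and the powers of $c_1(\O(1))$ push forward to the Chern classes of $-I$, up to sign. This lowers $n_i$ by one and raises $m$ by one, in a universal way. All spaces involved are smooth over $T$, so the argument is the same as over a point. When $\bn=0$, the self-intersection formula for diagonals reduces the push-forward from $\cS^m$ to a polynomial in the $\kappa_\mu$.

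Record cohomological degree by a variable $\epsilon$, and truncate at any order in $\epsilon$ and $q$. Then $P=P(\kappa)$ is a polynomial in finitely many $\kappa_\mu$. Evaluate the equivariant $\kappa$-classes of the test geometries at rational values of $(s_1,s_2)$, and let $\Sigma$ be the additive semigroup generated by the resulting vectors. Taking disjoint unions over products of the bases gives
\[
P(\xi+\xi')=P(\xi)P(\xi')\qquad\text{for }\xi,\xi'\in\Sigma.
\]
Since $\Sigma$ is Zariski dense in its linear span, this identity holds on the span. Subtracting the geometries with all $a_k=0$ and using Lemma \ref{test}, we see that the span contains the space $U$ of all vectors whose pure coordinates vanish. So $\log P$ is linear on $U$.

Finally, take any family and split its $\kappa$-vector as $\kappa^{\mathrm{pure}}+\kappa^{\mathrm{mixed}}$. The same family with trivial line bundles has $P=1$, by \eqref{stable}. Its disjoint unions with test geometries give $P(\kappa^{\mathrm{pure}}+\xi)=P(\xi)$ for $\xi\in\Sigma$, and hence as a polynomial identity in $\xi\in U$. Substituting $\xi=\kappa^{\mathrm{mixed}}$ shows that $\log P$ is a universal linear combination of mixed classes. Those of degree zero are absorbed into $A_{kl}$ and $A_k$.
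\end{proof}

\section{Multiple covers in families: an example}

Here we show that, in families, the terms with $r\ge2$ are needed for curves of every positive genus.

\begin{example}\label{example}
Let $\Gamma$ be a smooth curve of genus $\gamma\ge1$. Let $B=\PP^{2\gamma-2}$ and $\cS=\Gamma\times\PP(\O\oplus\O(1))$, and consider the class $2[\Gamma\times\mathrm{pt}]$. It has $h=2\gamma-1$, and both $[H]^\vir$ and $[\Mb_h]^\vir$ have dimension zero.

The Hilbert scheme is a $\PP^2$-bundle over $B$ with obstruction bundle $H^1(\O_\Gamma)\otimes T_{H/B}$. Let $s$ be the hyperplane class of $B$. At the three fixed sections the tangent weights are $(s,2s)$, $(s,-s)$ and $(-s,-2s)$, so
\[
\deg[H]^\vir=2^\gamma+(-1)^{\gamma-1}.
\]
A stable map of genus $h$ consists of an \'etale double cover $D\to\Gamma$ and a locally constant map $f$ from $D$ to a fibre $\PP^1$. Its obstruction space is $H^1(D,f^*T_{\PP^1})$. Each of the $4^\gamma-1$ connected covers contributes $\frac12\cdot2$, and the trivial cover contributes $\frac12(1+(-1)^{\gamma-1})^2$. Therefore
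\[
\deg[\Mb_h]^\vir=4^\gamma+(-1)^{\gamma-1}.
\]
By Theorem \ref{main}, the difference $4^\gamma-2^\gamma$ is the contribution of $(C_1,C_2)=(0,\Gamma)$. For $\gamma=1$ it equals $\deg[H_\Gamma]^\vir=2$, in agreement with Theorem \ref{taubes}. \hfill$\oslash$
\end{example}

\end{document}
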